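\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\setlist{nolistsep}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A refined energy bound for distinct cross-ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any $n$ complex numbers determine at least $n^3\exp(-C\sqrt{\log n})$ distinct cross-ratios, where $C$ is an absolute constant.
This establishes the conjectured exponent $3$, which is optimal, and improves the exponent $2+2/11$ due to Rudnev.

The proof bounds a logarithmic energy of the quadruples that share a cross-ratio, after a small set of exceptional pairs and quadruples has been removed.
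\end{abstract}

\section{Introduction}

When a group acts on a space, one can ask how few orbits are represented among the tuples of a finite set.
For rigid motions acting on pairs in the plane, this is the distinct distance problem, whose exponent was found by Guth and Katz \cite{GK}.
For projective transformations of a line, the first invariant is the \emph{cross-ratio} of four distinct points,
$$\lambda(a,b,c,d)=\frac{(a-b)(c-d)}{(a-c)(b-d)}.$$

Let $A\subset\CC$ have $n$ elements, and let $\mathcal C(A)$ be the set of its cross-ratios.
How small can $\mathcal C(A)$ be?
Fixing three of the points gives $|\mathcal C(A)|\geq n-3$.
Since $\lambda$ is invariant under translations and dilations, arithmetic and geometric progressions have $|\mathcal C(A)|=O(n^3)$.

The bound $|\mathcal C(A)|=\Omega(n^2)$ follows from work of Solymosi and Tardos \cite{ST}; see also Jones \cite{Jones}.
The best earlier result known to us is that of Rudnev \cite{Rudnev},
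\begin{equation}\label{eq:old}
|\mathcal C(A)|=\Omega\bigl(n^{2+2/11}\log^{-6/11}n\bigr).
\end{equation}
Progressions have been expected to give the correct exponent.
See \cite{IRR,Rudnev} for this question and its connections with bilinear forms and sum-product estimates.

\begin{conjecture}\label{conj}
For every $\eps>0$, we have $|\mathcal C(A)|=\Omega(n^{3-\eps})$, with the implied constant depending on $\eps$.
\end{conjecture}

We prove the conjecture, even with one of the four points held fixed.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every set $A$ of $n\geq4$ complex numbers has an element $a$ for which $\lambda(a,b,c,d)$, with $b,c,d\in A$, takes at least $n^3\exp(-C\sqrt{\log n})$ values.
\end{theorem}

We do not know whether the factor $\exp(-C\sqrt{\log n})$ can be replaced by a constant or a power of $\log n$.

The usual approach is to bound the energy, meaning the number of pairs of quadruples with equal cross-ratio, by an incidence theorem, and then to apply the Cauchy--Schwarz inequality.
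In his work on perpendicular bisectors, Lund \cite{Lund} refined this approach.
He bounded only the energy supported on a large, well-chosen set $\Pi$ of pairs, and gave a separate argument for the heavy configurations that obstruct the choice of $\Pi$.
We too discard some pairs, and never estimate the full energy.

We replace the incidence theorem by the product formula, and weight each coincidence by a logarithmic kernel.
Positivity of such kernels is the basis of the equidistribution theorems of Baker and Rumely \cite{BR} and of Favre and Rivera-Letelier \cite{FRL}.
As we understand it, the use of the product formula and a variance estimate in an Erd\H{o}s-type problem comes from OpenAI's work on pinned distances \cite{OAI}; no result of that paper is needed here.

The new difficulty is that, when $\lambda$ is small at some absolute value, we cannot tell whether $a$ is close to $b$ or $c$ is close to $d$.
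We show that, for almost every quadruple, a word of length $O(\sqrt{\log n})$ resolves this ambiguity at all absolute values at once, up to a small error.
The word plays the role of a fingerprint in the method of Kleitman and Winston \cite{KW}.

\section{Proofs}

A \emph{quadruple} always consists of four distinct points, in order.
Its cross-ratio determines that of each of its reorderings, and any three of its points together with the cross-ratio determine the fourth.

By the Nullstellensatz, there is a homomorphism to $\overline\QQ$ from the $\QQ$-algebra generated by $A$ and the inverses of its nonzero differences.
It is injective on $A$ and preserves equalities of cross-ratios.
Hence we may assume that $A$ lies in a number field $F$.

For each place $v$ of $F$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and let $w_v=[F_v:\QQ_v]/[F:\QQ]$.
Put $\delta_v=1$ if $v$ is archimedean, and $\delta_v=0$ otherwise.
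Then $\sum_v w_v\delta_v=1$, and the product formula states that $\sum_v w_v\log|x|_v=0$ for $x\neq0$.

\subsection{A kernel for each place}

The kernel $K_v$ below measures how close two points are at $v$, and $K_v^s$ is its truncation at height $s$.

\begin{lemma}\label{lem:kernel}
There are nonnegative symmetric kernels $K_v$ and $K_v^s$ $(s\geq0)$ on $A$, with $K_v(x,x)=\infty$, such that:
\begin{enumerate}[label=(\alph*)]
\item $K_v(x,y)=-\log|x-y|_v+h_v(x)+h_v(y)$, for functions $h_v$ that vanish for all but finitely many $v$;
\item $K_v(x,z)\geq\min(K_v(x,y),K_v(y,z))-\delta_v$;
\item for each $x$, at most $n/2$ points $y$ have $K_v(x,y)>3\delta_v$;
\item $0\leq\min(K_v,s)-K_v^s\leq\delta_v\min(1,e^{2(K_v-s)})$;
\item $K_v^s$ and $K_v^t-K_v^s$ are positive semidefinite for $s\leq t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smallest closed $v$-adic disc that is centered at a point of $A$ and contains more than $n/2$ points of $A$.
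Make an affine change of coordinate that turns it into the unit disc.
In this coordinate, put
$$\chi(x,y)=\frac{|x-y|_v}{\|x\|\,\|y\|},\qquad K_v=-\log\chi,$$
where $\|x\|=\max(1,|x|_v)$ if $\delta_v=0$, and $\|x\|=(1+|x|_v^2)^{1/2}$ if $\delta_v=1$.
The chordal metric $\chi$ is at most $1$, and is an ultrametric if $\delta_v=0$.
This gives (b).
Part (a) holds because, at all but finitely many places, all nonzero differences are units.

If (c) fails for $x$, then one of the offending points, say $y_0$, lies in the unit disc.
Every offending point $y$ has $\chi(y,y_0)<1$ if $\delta_v=0$, and $\chi(y,y_0)<1/10$ if $\delta_v=1$.
In both cases $|y-y_0|_v<1$, contrary to the choice of the disc.

If $\delta_v=0$, let $K_v^s=\min(K_v,s)=\int_0^s\one[K_v>t]\,dt$.
Each integrand is the indicator of an equivalence relation, which gives (e).
If $\delta_v=1$, let
$$K_v^s=-\tfrac12\log\bigl(\chi^2+e^{-2s}(1-\chi^2)\bigr)=\sum_{j\geq1}\frac{(1-e^{-2s})^j(1-\chi^2)^j}{2j}.$$
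The first expression gives (d).
Under stereographic projection to the unit sphere, $1-\chi^2$ becomes $(1+x\cdot y)/2$.
The powers of this kernel are positive semidefinite, so the second expression gives (e).
\end{proof}

We ignore the non-archimedean places at which $K_v$ vanishes off the diagonal, so only finitely many places remain.
By the product formula, there is a function $h$ on $A$ such that
\begin{equation}\label{eq:product}
\sum_v w_vK_v(x,y)=h(x)+h(y)\qquad(x\neq y).
\end{equation}
In particular, $h$ is negative at no more than one point.

The six pairs of a quadruple $(a,b,c,d)$ form three \emph{couples}, $\{ab,cd\}$, $\{ac,bd\}$ and $\{ad,bc\}$.
For a given $v$, let $P_1,P_2,P_3$ be the sums of $K_v$ over these couples, in this order.
Then
$$\Lambda_v:=P_1-P_2=-\log|\lambda|_v,\qquad P_3-P_2=-\log|1-\lambda|_v,$$
so $\lambda$ determines all the differences $P_i-P_j$.
Define $P_i^s$ and $\Lambda_v^s$ in the same way from $K_v^s$.

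\begin{lemma}\label{lem:four}
The two smallest of $P_1^s,P_2^s,P_3^s$ differ by $O(\delta_v)$, and $\Lambda_v^s$ is within $O(\delta_v)$ of the interval with endpoints $0$ and $\Lambda_v$.
\end{lemma}

\begin{proof}
Let $\widetilde K(x,y)$ be the maximum, over paths from $x$ to $y$ within the quadruple, of the least value of $K_v$ on an edge of the path.
By Lemma \ref{lem:kernel}(b,d), replacing $K_v$ by $\widetilde K$ and $K_v^s$ by $\min(\widetilde K,s)$ costs $O(\delta_v)$.
The relations $\widetilde K>t$ are nested equivalence relations.
Let $N_i(t)$ count the pairs of the $i$th couple that are equivalence classes at level $t$.
A class of three or four points contributes equally to all couples, so after the replacement $P_i^s-P_j^s=\int_0^s(N_i-N_j)\,dt$, also for $s=\infty$.
Pairs from different couples share exactly one point, so by nestedness at most one $N_i$ is not identically zero.
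Both claims follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put
$$L=\log n,\qquad\alpha=e^{-\sqrt L},\qquad k=\alpha^{-120}.$$
It suffices to reach a contradiction from the assumption that, for arbitrarily large $n$, there is a set $A$ such that
\begin{equation}\label{eq:assume}
\lambda(a,\cdot,\cdot,\cdot)\text{ takes at most }n^3/k^3\text{ values, for every }a\in A.
\end{equation}
Asymptotic notation refers to $n\to\infty$.

There are four steps.
We first show that $a$, $\lambda$ and a short word nearly determine the large values of $K_v(a,b)$.
We then treat the points $b$ that are too often nearly determined by $a$ and $\lambda$.
Next we choose $\Pi$ and bound the energy on it.
Finally, the Cauchy--Schwarz inequality shows that a typical quadruple has a cross-ratio whose absolute values are too close to $1$.

\medskip
\noindent{\bf Refining the quadruples.}
Let $B\subseteq A$ with $|B|\geq0.9n$, and let $x,y$ be independent uniform points of $B$.
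Let $\tau_v$ be the least $\tau\geq0$ with $\Pr[K_v(x,y)>\tau]\leq\alpha^4$.
Define
\begin{gather*}
T_v=2(\tau_v+\delta_vL),\qquad U_v=\max(K_v-T_v,0),\\
H_v=\delta_v+\E\min(K_v(x,y),T_v),\qquad H=\sum_vw_vH_v\geq1.
\end{gather*}
A pair is \emph{deep} at $v$ if $K_v>T_v/2$ on it.
All of these notions depend on $B$.
If $xy$ and $xy'$ are deep, then $K_v(y,y')>\tau_v$.
Also $\alpha^4\tau_v\leq H_v$.
Hence
\begin{equation}\label{eq:sparse}
\Pr_y[xy\text{ is deep at }v]\leq\alpha^2\ \text{ for every }x\in B,\qquad T_v\leq\alpha^{-5}H_v.
\end{equation}

\begin{lemma}\label{lem:refine}
We can choose $B$, a partition of $B\setminus\{a\}$ into \emph{$a$-cells} for each $a\in B$, a function $D\geq0$ on $B^2$, and a set of \emph{good} quadruples of $B$, each labeled by one of at most $\alpha^{-51}$ \emph{words}, such that:
\begin{enumerate}[label=(\alph*)]
\item $\E D(x,y)=O(H/L^2)$, and if $b,b'$ lie in the same $a$-cell, then
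$$\sum_vw_v|U_v(a,b)-U_v(a,b')|\leq D(a,b)+D(a,b');$$
\item each point lies in at most $\sqrt\alpha\,n^3$ quadruples of $B$ that are not good;
\item if the good quadruples $(a,b,c,d)$ and $(a,b',c',d')$ have the same cross-ratio and the same word, then $b,b'$ lie in the same $a$-cell.
\end{enumerate}
\end{lemma}

\begin{proof}
We run a random process, starting with $B=A$.
For each $a\in B$ it maintains a \emph{main} and an \emph{auxiliary} partition of the pairs $(a,x)$ with $x\in B\setminus\{a\}$.
It also maintains one auxiliary partition of all ordered pairs of distinct points of $B$.
Initially each partition has one part.
For a quadruple $(a,b,c,d)$, we follow $ab$ in the main partition of $a$, the pairs $ac,ad$ in the auxiliary partition of $a$, and $cd,bd,bc$ in the partition of all pairs.
A part, and each pair in it, is \emph{active} at $v$ if at least an $\alpha$ fraction of the part is deep at $v$.

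\emph{The process.}
Give the set of $(v,t)$ with $0<t<t_0$ the measure $w_v\,dt$.
Here $t_0$ is fixed so large that it exceeds twice every finite value of every $K_v$, and the total mass $W$ exceeds every possible value of $H$.
At each step, sample $(v,t)$ from the normalized measure.
If $t\leq T_v$, do nothing.
Otherwise give each pair the bit $\one[K_v>t]$, except that all pairs in active auxiliary parts get the bit $0$.
Split every part according to the bits.

The \emph{default} bit of a part is its majority bit, with ties going to $0$.
A pair \emph{deviates} if its bit is not the default.
A deviation is \emph{rare} if the pair is inactive.
All auxiliary deviations are rare, and an inactive pair deviates exactly when $K_v>t$.
A deviation at least halves the part containing the pair, and a rare one multiplies its size by less than $\alpha$.
Thus a quadruple has $O(L)$ deviations in total, of which at most $12\sqrt L$ are rare.
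Its \emph{word} lists its six bits at each step at which it has a rare deviation, without recording the step numbers.
There are at most $65^{12\sqrt L}\leq\alpha^{-51}$ words.

Let $S_1=P_1-P_2$, $S_2=P_2-P_1$ and $S_3=P_3-P_1$.
A quadruple raises an \emph{alarm} if, for some $i$, both pairs of the $i$th couple are inactive and $S_i>t$.
Its \emph{guess} is the default bit of $ab$ if one of $ac,ad,cd$ is active, and is $\one[S_1>t]$ otherwise.
It \emph{fails} at a step with $t>T_v$ if
\begin{enumerate}[label=(F\arabic*),leftmargin=3em]
\item it has a rare deviation and raises no alarm, or
\item it raises an alarm and has no rare deviation, or
\item $ab$ is active and its bit differs from the guess.
\end{enumerate}
After each step, delete from $B$ every point that lies in more than $\sqrt\alpha\,n^3$ of the quadruples that have ever failed.
Remove its pairs from the partitions, and recompute $T_v$ and $H_v$.
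Stop when $|B|<0.9n$, or when the sum of $H/W$ over the steps performed reaches $L^3$.
Since $H\geq1$, the number of steps is bounded.

At any time, call a quadruple of $B$ good if it has not yet failed, and take the $a$-cells from the main partition of $a$.
Then (b) holds.
For (c), note that $\lambda$ and the current six parts of a quadruple determine its alarm and its guess.
Suppose that it does not fail.
If there is an alarm, its six bits are the next letter of its word.
If there is none, they are all $0$, except that the bit of an active $ab$ is the guess.
By induction, $a$, $\lambda$ and the word determine all six parts.

\emph{Failures are few.}
Fix the state before a step, and a place $v$.
Let $D_v(e)$ be the length of the set of $t>T_v$ for which the pair $e$ would deviate in its partition.
For inactive $e$ this is $U_v(e)$.
Take a uniform quadruple of $B$, and let $\Delta_v$ be the sum of $\E D_v(e)$ over its six pairs.
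Put $Y(e)=K_v(e)$ if $e$ is inactive or not deep, and $Y(e)=0$ otherwise.
Then $\E Y(e)=O(H_v+\Delta_v)$.

Let $e,f$ be two different pairs of the quadruple, and condition on the points of $e$.
By \eqref{eq:sparse}, $f$ is deep with probability $O(\alpha^2)$.
Moreover, if $e,f$ are disjoint or both contain $a$, then $f$ is active with probability $O(\alpha)$, because in each partition the active pairs outnumber the deep pairs by a factor of at most $1/\alpha$.
We use these two facts to bound the expected length of the set of $t$ that cause a failure.

In (F1), some inactive $e$ has $K_v(e)>t$.
Let $\{e,e'\}$ be its couple, say the $i$th, and let $\{f,f'\}$ be the couple subtracted in $S_i$.
The cases in which $e'$ is active, or $f$ or $f'$ is deep, contribute $O(\alpha\Delta_v)$.
Otherwise $S_i\leq t$, and so
$$K_v(e)-Y(f)-Y(f')\leq t<K_v(e).$$
Since $e$ is deep, this contributes $O(\alpha^2(H_v+\Delta_v))$.

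In (F2), some couple $\{e,e'\}$ of inactive pairs has $K_v(e),K_v(e')\leq t<K_v(e)+K_v(e')$.
As $t>T_v$, one of the two is deep, say $e$, and $t$ lies in an interval of length $Y(e')$.
This contributes $O(\alpha^2(H_v+\Delta_v))$.

In (F3), if one of $ac,ad,cd$ is active, then $ab$ deviates, which contributes $O(\alpha\Delta_v)$.
Suppose that all three are inactive.
If $K_v(ab)\leq t<S_1$, then $t$ lies in an interval of length $Y(cd)$.
Since $ab$ is active, this contributes $O(\alpha(H_v+\Delta_v))$.
If $S_1\leq t<K_v(ab)$, then $ab$ is deep, and Lemma \ref{lem:kernel}(b) for $a,b,d$ gives
$$t\geq\max(S_1,0)\geq K_v(ab)-Y(ac)-Y(ad)-\delta_v.$$
This contributes $O(\alpha^2(H_v+\Delta_v))$.

\emph{Choosing the time.}
Let $\Delta=\sum_vw_v\Delta_v$.
Given the past, the expected number of quadruples that fail at a step is $O(\alpha n^4(H+\Delta)/W)$.
The expected number of deviations at that step, summed over all quadruples, is $\Omega(n^4\Delta/W)$.
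Summing over the steps, we find that $\sum\Delta/W$ has expectation $O(L)$, and hence that the total number of failed quadruples has expectation $O(\alpha L^3n^4)$.
By Markov's inequality, some outcome satisfies both bounds, with larger constants.

In this outcome, only $O(\sqrt\alpha L^3n)=o(n)$ points are deleted, so the process ends with $\sum H/W\geq L^3$.
Hence $\Delta=O(H/L^2)$ before some step.
Take the state at that time, and let $D(a,b)=\sum_vw_vD_v(ab)$, computed in the main partition, with $D(a,a)=0$.
If $b,b'$ share an $a$-cell and $t>T_v$ lies strictly between $K_v(a,b)$ and $K_v(a,b')$, then one of the two pairs would deviate.
This proves (a).
\end{proof}

From now on, all points belong to $B$, and expectations are over uniform points, pairs or quadruples of $B$.
A superscript $T$ means truncation at $T_v$.
Let
\begin{gather*}
G=\sum_vw_vK_v^T,\qquad\overline G(x)=\E_yG(x,y),\qquad u=\sum_vw_vU_v,\\
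\rho(x,y)=\frac1n+\sum_vw_v\delta_v\one[xy\text{ is deep at }v].
\end{gather*}
The kernel $G$ is positive semidefinite, with $0\leq G\leq\alpha^{-5}H$ and $\E G\leq H$.
Also $\rho\leq2$ and $\E\rho=O(\alpha^2)$.
By \eqref{eq:product} and Lemma \ref{lem:kernel}(d),
\begin{equation}\label{eq:split}
0\leq h(x)+h(y)-G(x,y)-u(x,y)\leq\rho(x,y)\qquad(x\neq y).
\end{equation}
We call an event of probability $O(\alpha^6)$ \emph{negligible}.
It contributes $o(H)$ to the expectation of any quantity of size $O(\alpha^{-5}H)$.

\medskip
\noindent{\bf Handling heavy points.}
The \emph{fiber} of $(a,b,c,d)$ consists of the quadruples with the same first point and the same cross-ratio.
Suppose that it has $M$ members, of which $m$ have second point $b$.
We call $(a,b,c,d)$ \emph{spread} if $m\leq M/k$, and \emph{rich} if $m\geq k$.
Neither notion depends on the order of $c$ and $d$.
A pair $(a,b)$ of distinct points is \emph{isolated} if the $a$-cell of $b$ has fewer than $\alpha^{-20}$ points.

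\begin{lemma}\label{lem:count}
Fix $a$. Among the quadruples $(a,b,c,d)$,
\begin{enumerate}[label=(\alph*)]
\item at most $n^3/k$ are neither spread nor rich;
\item at most $n^3/k$ are such that neither $(a,b,c,d)$ nor $(a,c,b,d)$ is spread;
\item at most $\alpha^{49}n^3$ are good and spread, with $(a,b)$ isolated.
\end{enumerate}
Moreover, $(a,b)$ is isolated for only $O(\alpha^{1/4}n)$ points $b$.
\end{lemma}

\begin{proof}
By \eqref{eq:assume}, there are at most $n^3/k^3$ fibers.
A quadruple in (a) has a fiber of size less than $k^2$.
In (b), each fiber allows at most $k$ choices of $b$ and at most $k$ choices of $c$, and these determine $d$.
In (c), Lemma \ref{lem:refine}(c) shows that a fiber of size $M$ allows at most $\alpha^{-51}\alpha^{-20}$ choices of $b$, each occurring at most $M/k$ times.

By (b), (c) and Lemma \ref{lem:refine}(b), only $O(\sqrt\alpha\,n^3)$ quadruples have both $(a,b)$ and $(a,c)$ isolated.
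This gives the last claim.
\end{proof}

Call $b$ \emph{heavy} if $(a,b)$ is isolated for at least $n/L$ points $a$.
There are $O(L\alpha^{1/4}n)$ heavy points.
This bound alone would still allow them to carry most of $\E G$, which we now rule out.

\begin{lemma}\label{lem:heavy}
$\E\bigl[\one[b\text{ is heavy}]\,\overline G(b)\bigr]=o(H)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:count}(a,c), at most $2\alpha^{49}n^4$ good quadruples $(a,b,c,d)$ with $(a,b)$ isolated are not rich.
Let $Z$ be the set of heavy points that are the second point of at most $\alpha n^3$ of these.
The other heavy points form a negligible set.
Put $J(b)=H+\overline G(b)+\E_cD(b,c)$, so that $\E J=O(H)$.
We claim that
\begin{equation}\label{eq:height}
h(b)\leq O(L^3J(b))\qquad(b\in Z).
\end{equation}

Fix $b\in Z$.
Order the points $x$ with $(x,b)$ isolated by the value of $h$.
Take $a$ from the upper half, $c$ from the lower half, and $d$ arbitrary.
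This gives $\Omega(n^3/L^2)$ quadruples $(a,b,c,d)$.
All but $O(n^3/L^3)$ of them are rich, are good in every order, and satisfy
\begin{gather*}
G(a,c)+D(a,c)\leq L^3H,\qquad G(b,c)+D(b,c)\leq L^3J(b),\\
h(c)\geq0,\qquad\sum_vw_vU_v(b,c)\one[ac\text{ is deep at }v]\leq\tfrac12u(b,c).
\end{gather*}
Here we used Markov's inequality, together with \eqref{eq:sparse} for the last condition.

The rich quadruples with second point $b$ give at most $n^3/k$ values of $(a,\lambda)$.
There are at most $\alpha^{-102}$ choices for the words of $(a,c,b,d)$ and $(b,c,a,d)$.
Hence two of our quadruples, $(a,b,c,d)$ and $(a,b,c',d')$, agree in all of these data.
Then $c\neq c'$, and $c,c'$ share both an $a$-cell and a $b$-cell.

By Lemma \ref{lem:kernel}(b), for $p=a$ and for $p=b$,
$$U_v(c,c')\geq U_v(p,c)-|U_v(p,c)-U_v(p,c')|-\delta_v.$$
Use $p=a$ at the places where $ac$ is deep, and $p=b$ elsewhere.
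Summing and applying Lemma \ref{lem:refine}(a), we get
$$u(c,c')\geq u(a,c)+\tfrac12u(b,c)-O(L^3J(b)).$$
On the other hand, \eqref{eq:split} and $h(c')\leq h(a)$ give
$$u(c,c')\leq h(c)+h(a)\leq u(a,c)+G(a,c)+2.$$
Thus $u(b,c)=O(L^3J(b))$.
Since $h(b)\leq h(b)+h(c)\leq G(b,c)+u(b,c)+2$, this proves \eqref{eq:height}.

Now apply the Cauchy--Schwarz inequality to the positive semidefinite kernel $G$, and use $G(x,y)\leq h(x)+h(y)$ off the diagonal:
\begin{align*}
\bigl(\E[\one_Z\overline G]\bigr)^2&\leq H\,\E[\one_Z(x)\one_Z(y)G(x,y)]\\
&=O\left(\frac{L^3|Z|}{n}+\frac{\alpha^{-5}}{n}\right)H^2=o(H^2).\qedhere
\end{align*}
\end{proof}

\noindent{\bf Bounding the energy.}
Center the kernel $G$ by setting
$$g(x,y)=G(x,y)-\overline G(x)-\overline G(y)+\E G,$$
and define $g_v^s$ from $K_v^s$ in the same way.
Centering preserves positive semidefiniteness.
We have $g=\sum_vw_vg_v^T$, $\E g=0$ and $|g|\leq2\alpha^{-5}H$.
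We extend kernels bilinearly to measures, and call $g(\sigma,\sigma)$ the \emph{energy} of a probability measure $\sigma$.

Let $\psi=h-\overline G$ and $\eta=D+2\rho+\alpha H$, so that $\E\eta=o(H)$.
Put
$$\beta(a,b)=g(a,b)+\psi(b)-\psi(a)+\eta(a,b).$$
Suppose that $b\neq b'$ lie in the same $a$-cell.
By Lemma \ref{lem:kernel}(b), we have $U_v(b,b')\geq\min(U_v(a,b),U_v(a,b'))-\delta_v$, and the term $\delta_v$ is needed only when $ab$ and $ab'$ are both deep.
Therefore Lemma \ref{lem:refine}(a) gives
$$u(b,b')\geq\tfrac12\sum_{x\in\{b,b'\}}\bigl(u(a,x)-D(a,x)-\rho(a,x)\bigr).$$
Eliminating $u$ by means of \eqref{eq:split}, we obtain
\begin{equation}\label{eq:cell}
g(b,b')\leq\tfrac12\bigl(\beta(a,b)+\beta(a,b')\bigr)-\alpha H.
\end{equation}

Our refined set of pairs is the symmetric set
$$\Pi=\{(a,b)\in B^2:a\neq b,\ \beta(a,b)\geq0,\ \beta(b,a)\geq0\}.$$

\begin{lemma}\label{lem:Pi}
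Each of
$$\E\bigl[\one_{\Pi^c}(a,b)\,(H+\overline G(a)+\overline G(b))\bigr],\qquad\E|g|,\qquad\E[\one_\Pi\beta]$$
is $o(H)$.
\end{lemma}

\begin{proof}
Suppose that an $a$-cell contains $j$ points $b$ with $\beta(a,b)<0$.
Summing $g$ over all ordered pairs of them and using \eqref{eq:cell} gives $0\leq2j\alpha^{-5}H-j(j-1)\alpha H$, so $j\leq\alpha^{-7}$.
Hence the non-isolated pairs with $\beta<0$ form a negligible set, as does the diagonal.

For the first quantity, it remains by symmetry to consider isolated pairs $(a,b)$.
The terms $H+\overline G(a)$ contribute $O(\alpha^{1/4}H)$ by Lemma \ref{lem:count}.
The term $\overline G(b)$ contributes $o(H)$ for heavy $b$ by Lemma \ref{lem:heavy}, and $O(H/L)$ for the other $b$.

Off $\Pi$, we use $g(a,b)\geq-\overline G(a)-\overline G(b)$.
On $\Pi$, adding the two defining inequalities gives $2g(a,b)\geq-\eta(a,b)-\eta(b,a)$.
So the negative part of $g$ has mean $o(H)$.
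Since $\E g=0$, we get $\E|g|=o(H)$.
Finally, the terms in $\psi$ cancel when summed over the symmetric set $\Pi$, so $\E[\one_\Pi\beta]=\E[\one_\Pi(g+\eta)]=o(H)$.
\end{proof}

We can now show that the refined fibers have small energy, and hence that $g_v^s(a,b)$ is nearly uncorrelated with functions of $\lambda$.

\begin{lemma}\label{lem:energy}
Let $\mathcal S$ be any set of good, spread quadruples $(a,b,c,d)$ with $(a,b)\in\Pi$.
Let $\phi_v\in\{-1,1\}$ and $s_v\in[0,T_v]$ be functions of the cross-ratio, with $\E\sum_vw_vs_v=O(H)$.
Then
$$\Bigl|\E\Bigl[\one_{\mathcal S}\sum_vw_v\phi_vg_v^{s_v}(a,b)\Bigr]\Bigr|=o(H).$$
\end{lemma}

\begin{proof}
Partition $\mathcal S$ into classes according to the fiber and the word.
In a fiber of size $M$, discard the classes with fewer than $\alpha^{-20}M/k$ members.
This removes at most an $\alpha^{49}$ fraction of all quadruples, which is negligible.

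For a remaining class, let $p$ be its probability and let $\sigma$ be the distribution of its second point.
Since the quadruples are spread, the atoms of $\sigma$ are at most $\alpha^{20}$.
The support of $\sigma$ lies in one $a$-cell, and $\beta(a,\cdot)\geq0$ on it.
So \eqref{eq:cell} gives $g(\sigma,\sigma)\leq\beta(a,\sigma)+2\alpha^{15}H$.
Summing over the classes and applying Lemma \ref{lem:Pi}, we obtain the energy bound
$$\sum p\,g(\sigma,\sigma)=o(H).$$

On each class, $\phi_v$ and $s_v$ are constant.
By Lemma \ref{lem:kernel}(e),
$$|g_v^{s_v}(a,\sigma)|^2\leq g_v^{s_v}(a,a)\,g_v^{s_v}(\sigma,\sigma)\leq2s_v\,g_v^T(\sigma,\sigma).$$
The Cauchy--Schwarz inequality over classes and places now bounds the contribution of the remaining classes by
$$\Bigl(2\,\E\sum_vw_vs_v\Bigr)^{1/2}\Bigl(\sum p\,g(\sigma,\sigma)\Bigr)^{1/2}=o(H).$$
This proves the lemma.
\end{proof}

\noindent{\bf Finishing the proof.}
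For a quadruple, let
$$\Theta=\min_{i\neq j}\sum_vw_v|P_i^T-P_j^T|.$$
This does not depend on the order of the four points.

\begin{lemma}\label{lem:theta}
$\E\Theta=o(H)$.
\end{lemma}

\begin{proof}
Say that a pair $\{x,y\}$ of a quadruple is \emph{usable} if some reordering that begins with $x,y$ or with $y,x$ is spread.
Let $\mathcal W$ be the set of quadruples $(a,b,c,d)$ that are good in every order, have all their pairs in $\Pi$, and have $ab,cd,ac,bd$ usable.

Fix a constant $R\geq1$.
Let $\phi_v$ be the sign of $\Lambda_v$, taken to be $1$ at zero, and let $s=s_v=\min(T_v,R(|\Lambda_v|+\delta_v))$.
Let $X_v$ be $\delta_v$ plus the sum of $\min(K_v,T_v)$ over the six pairs.
Then $s_v\leq RX_v$ and $\E X_v=O(H_v)$.
We have
$$\Lambda_v^s=g_v^s(a,b)+g_v^s(c,d)-g_v^s(a,c)-g_v^s(b,d).$$
For each of the four terms, split $\mathcal W$ into two sets according to which order of that pair is spread, reorder the points, and apply Lemma \ref{lem:energy}.
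This gives
\begin{equation}\label{eq:corr}
\E\Bigl[\one_{\mathcal W}\sum_vw_v\phi_v\Lambda_v^s\Bigr]=o(H).
\end{equation}

We claim that
$$|\Lambda_v^T|\leq\phi_v\Lambda_v^s+O\bigl(X_v/R+\delta_v/n+\delta_v\one[\text{some pair is deep at }v]\bigr).$$
Suppose first that $s=T_v$.
There is nothing to prove unless $\phi_v\Lambda_v^T<0$.
In that case $|\Lambda_v^T|=O(\delta_v)$ by Lemma \ref{lem:four}, and if no pair is deep, then $|\Lambda_v^T|\leq|\Lambda_v^T-\Lambda_v|=O(\delta_v/n)$ by Lemma \ref{lem:kernel}(d).
Now suppose that $s<T_v$.
If $K_v\leq s/2$ on every pair, then $\Lambda_v^s$ and $\Lambda_v^T$ are within $O(\delta_ve^{-R})$ of $\Lambda_v$.
Otherwise $R(|\Lambda_v|+\delta_v)=s\leq2X_v$, and Lemma \ref{lem:four} shows that both are $O(X_v/R)$.
This proves the claim.

Combining the claim with \eqref{eq:corr} and \eqref{eq:sparse}, we get
$$\E[\one_{\mathcal W}\Theta]\leq\E\Bigl[\one_{\mathcal W}\sum_vw_v|\Lambda_v^T|\Bigr]\leq o(H)+O(H/R).$$
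As $R$ is arbitrary, the quadruples with some reordering in $\mathcal W$ contribute $o(H)$ to $\E\Theta$.

If no reordering of a quadruple is counted in Lemma \ref{lem:count}(b), then its unusable pairs are disjoint, and so lie in a single couple.
Hence a quadruple with no reordering in $\mathcal W$ belongs to a negligible set, or has a reordering that is not good, or has a pair outside $\Pi$.
For these quadruples we use
$$\Theta\leq\sum_{xy}G(x,y)\leq\sum_{xy}\bigl(|g(x,y)|+\overline G(x)+\overline G(y)\bigr),$$
where the sums run over the six pairs.
By Lemmas \ref{lem:refine}(b) and \ref{lem:Pi}, their contribution is also $o(H)$.
\end{proof}

We show next that $H=O(1)$.
Suppose that the minimum defining $\Theta$ is attained by $i,j$, and let $l$ be the third index.
By Lemma \ref{lem:four}, the negative part of $P_l^T-P_i^T$ is at most $|P_i^T-P_j^T|+O(\delta_v)$.
Also, $\sum_vw_v(P_l^T-P_i^T)$ is a signed sum of four values of $g$.
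It follows that all three sums in the definition of $\Theta$ are $O(\Theta+\sum_{xy}|g(x,y)|+1)$.
By Lemmas \ref{lem:Pi} and \ref{lem:theta},
$$\E\sum_vw_v|\Lambda_v^T|\leq o(H)+O(1).$$
On the other hand, fix $v$, $a$ and $b$.
By Lemma \ref{lem:kernel}(c), with probability at least $1/10$ both $K_v(a,c)$ and $K_v(b,d)$ are at most $3\delta_v$, and then $\Lambda_v^T\geq K_v^T(a,b)-6\delta_v$.
By \eqref{eq:sparse}, the diagonal contributes only $o(H_v)$ to $H_v$.
Hence $\E|\Lambda_v^T|\geq H_v/20-O(\delta_v)$.
Comparing the two bounds, we find that $H\leq H_0$ for an absolute constant $H_0$.
In particular, $\E\Theta=o(1)$.

Finally, we use the archimedean places.
Kelly \cite{Kelly} proved that any seven points of the plane include three that determine three distinct distances.
Given eight distinct points of the Riemann sphere, send one to infinity by a M\"obius transformation and apply this to the other seven.
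We obtain a quadruple with $P_1,P_2,P_3$ distinct, since their differences are the logarithms of the ratios of those three distances.
By compactness, there is a constant $c_0>0$ such that any eight points with pairwise chordal distances at least $e^{-200H_0}$ include a quadruple with $\min_{i\neq j}|P_i-P_j|\geq c_0$.

The archimedean places with $H_v\leq2H_0$ have total weight at least $1/2$.
At such a place $T_v\geq2L$, so $\Pr[K_v(x,y)>200H_0]\leq1/100$.
Thus, with probability at least $1/2$, eight random points of $B$ are separated as above.
On such points $K_v^T=K_v-o(1)$, by Lemma \ref{lem:kernel}(d).
Hence $\E\min_{i\neq j}|P_i^T-P_j^T|=\Omega(1)$ at each of these places, and so $\E\Theta=\Omega(1)$.
This contradiction shows that \eqref{eq:assume} fails for all large $n$, and proves Theorem \ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{BR} M. Baker and R. Rumely, Equidistribution of small points, rational dynamics, and potential theory, \emph{Ann. Inst. Fourier} 56 (2006), 625--688.

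\bibitem{FRL} C. Favre and J. Rivera-Letelier, \'Equidistribution quantitative des points de petite hauteur sur la droite projective, \emph{Math. Ann.} 335 (2006), 311--361.

\bibitem{GK} L. Guth and N. H. Katz, On the Erd\H{o}s distinct distances problem in the plane, \emph{Ann. of Math.} 181 (2015), 155--190.

\bibitem{IRR} A. Iosevich, O. Roche-Newton and M. Rudnev, On discrete values of bilinear forms, \emph{Sb. Math.} 209 (2018).

\bibitem{Jones} T. G. F. Jones, New results for the growth of sets of real numbers, preprint, 2012.

\bibitem{Kelly} L. M. Kelly, Solution to Problem E735 (Isosceles $n$-points), \emph{Amer. Math. Monthly} 54 (1947), 227--229.

\bibitem{KW} D. J. Kleitman and K. J. Winston, On the number of graphs without 4-cycles, \emph{Discrete Math.} 41 (1982), 167--172.

\bibitem{Lund} B. Lund, A refined energy bound for distinct perpendicular bisectors, arXiv:1604.02059.

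\bibitem{OAI} OpenAI, The weak pinned planar distance theorem, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Rudnev} M. Rudnev, On distinct cross-ratios and related growth problems, preprint, 2017.

\bibitem{ST} J. Solymosi and G. Tardos, On the number of $k$-rich transformations, \emph{Proc. 23rd Symposium on Computational Geometry} (2007), 227--231.

\end{thebibliography}

\end{document}
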